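# Undecidable membership in arithmetic hyperbolic lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every arithmetic lattice in $\mathrm{Isom}(\mathbb H^n)$, $n\ge4$, has a finitely generated subgroup with undecidable membership problem. For $n\ge5$ the subgroup can be taken to be a free product of surface groups and a free group. This strengthens the theorems of Sun and Bogachev–Slavich–Sun that these lattices are not LERF. The method also gives free subgroups with undecidable membership problem in a one-relator group and in a hyperbolic free-by-cyclic group.

## 1. Introduction

A subgroup is *separable* if it is an intersection of finite-index subgroups. A group is *LERF* if all its finitely generated subgroups are separable. The *membership problem* for a fixed subset $L$ of a finitely generated group asks whether a given word represents an element of $L$. A finitely generated separable subgroup of a finitely presented group has decidable membership problem: enumerate its elements and the finite quotients of the group in parallel.

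### Previous results

Lattices in $\mathrm{Isom}(\mathbb H^n)$ are LERF for $n=2$ (Scott) and $n=3$ (Agol [Ag2], Wise [Wi]). Sun [S1] proved that arithmetic lattices with $n\ge4$ are not LERF, leaving out cocompact lattices in dimension 4 and trialitarian lattices in dimension 7. Sun [S2] settled the first case and Bogachev–Slavich–Sun [BSS] the second. So no arithmetic lattice with $n\ge 4$ is LERF.

Failure of LERF does not imply undecidability. Mixed 3-manifold groups are not LERF [S1], but all their finitely generated subgroups have decidable membership problem [FW].

Undecidable membership occurs in $F_2\times F_2$ (Mihailova). Kazachkov [Ka] recently showed that it occurs for free subgroups of right-angled Artin groups on cycles of length at least 5. All these groups contain $F_2\times\mathbb Z$, so none embeds in a hyperbolic lattice. Rips [Ri] built word-hyperbolic examples, in which the subgroup is not finitely presented.

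### New results

**Theorem A.** *Every arithmetic lattice $\Gamma<\mathrm{Isom}(\mathbb H^n)$ with $n\ge4$ has a finitely generated subgroup $L$ with undecidable membership problem. If $n\ge5$, then $L$ can be chosen to be*

* *free, if $\Gamma$ is not cocompact;*
* *a free product of closed surface groups and a free group, if $\Gamma$ is cocompact.*

Such an $L$ is not separable, so Theorem A implies the non-LERF theorems for arithmetic lattices in [S1, S2, BSS]. Since $\Gamma$ has solvable word problem, the distortion of $L$ has no recursive upper bound.

**Corollary B.**

1. *In an arithmetic lattice in $\mathrm{Isom}(\mathbb H^n)$, all finitely generated subgroups have decidable membership problem if and only if $n\le3$.*
2. *The non-arithmetic lattices of [GPS] and [BT] in dimension $n\ge5$ have finitely generated subgroups with undecidable membership problem.*

Part 2 holds because those lattices contain arithmetic lattices of dimension $n-1$.

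**Theorem C.** *Each of the following has a finitely generated free subgroup with undecidable membership problem:*

1. *the one-relator group $\langle a,w\mid [a,w^{-2}aw^2]\rangle$;*
2. *some word-hyperbolic group $F_r\rtimes\mathbb Z$ with $r$ finite.*

The membership problem for one-relator groups is listed as open in [GL]. To my knowledge Theorems A and C are new. The conjecture of [BSS] that no lattice with $n\ge4$, arithmetic or not, is LERF is not settled here.

### Method and credit

The nonseparable subgroups of [RW, Liu, S1] are glued from fibres whose slopes do not match around a cycle. We use this mismatch to iterate a piecewise affine map, which simulates a counter machine as in Conway [Co].

The closest precedent is [Ka], which encodes pairs of arithmetic progressions in a double coset $HF$, with $F$ free of rank two. We need $F$ to be cyclic, and we can only use slopes close to 1. Section 2 removes these two obstacles. Section 3 passes from double cosets to subgroups by Niblo's doubling trick [Ni]. Sections 4 and 5 embed the resulting group in every arithmetic lattice.

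## 2. A non-recursive orbit

Let $V$ be a finite set of *states*. A *rule* from $v\in V$ to $w\in V$ is a bijection between arithmetic progressions,
$$(v,\,r+ak)\longmapsto (w,\,s+bk)\qquad(k\in\mathbb Z),$$
where $r,s\in\mathbb Q$ and $a,b\in\mathbb Q_{>0}$.

A *system* is a finite set of rules with pairwise disjoint domains and pairwise disjoint ranges. It defines a partial injection $f$ of $V\times\mathbb Q$. The system is *integral* if all $r,s,a,b$ are integers. A *line* is a set $\{f^k(x):k\in\mathbb Z\}$ in which all the $f^k(x)$ are defined and distinct.

**Lemma 2.1.** *Some integral system has a non-recursive line.*

*Proof.* An instruction of a counter machine passes from a state $q$ to a state $q'$. It increments a counter, decrements it, leaves it unchanged, tests that it is zero, or tests that it is positive. The machine is deterministic and reversible if any two distinct instructions with the same source, or with the same target, are the two tests of one counter.

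Morita [Mo] proved that such machines simulate all deterministic counter machines. So there is one, with state set $S$ and a state $q_*$ that has no outgoing instruction, for which the set of configurations that reach $q_*$ is not recursive.

Choose distinct primes $p_0,p_1,\dots$, with $p_i$ assigned to counter $i\ge1$. Replace an instruction on counter $i$ by the map $(q,x)\mapsto(q',p_0y)$, defined for integers $x$ as follows.

| Instruction | Condition on $x$ | $y$ |
|---|---|---|
| increment | none | $p_ix$ |
| decrement | $p_i$ divides $x$ | $x/p_i$ |
| no change | none | $x$ |
| positive test | $p_i$ divides $x$ | $x$ |
| zero test | $p_i$ does not divide $x$ | $x$ |

These maps form an integral system, with partial injection $F$ of $S\times\mathbb Z$. The $p_i$-adic valuations of $x\neq0$ simulate the counters. Hence the set $B$ of points whose forward orbit reaches $\{q_*\}\times\mathbb Z$ is not recursive.

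The backward orbit $B_x$ of $(q_*,x)$ is finite. For $x\ne0$, the $p_0$-adic valuation drops at each backward step. For $x=0$, the orbit lies in $S\times\{0\}$, and it has no repetition because $F$ is injective and undefined at $(q_*,0)$. Also $B=\bigsqcup_{x\in\mathbb Z}B_x$.

We now run the machine in both directions, in the spirit of Bennett's reversible computation. Take two copies $\zeta^-,\zeta^+$ of each $\zeta\in S\times\mathbb Z$, and define
$$
\begin{aligned}
\zeta^-&\mapsto F^{-1}(\zeta)^- &&(\zeta\in\operatorname{range}F),\\
\zeta^-&\mapsto \zeta^+ &&(\zeta\notin\operatorname{range}F),\\
\zeta^+&\mapsto F(\zeta)^+ &&(\zeta\in\operatorname{dom}F),\\
(q_*,x)^+&\mapsto(q_*,x+1)^- &&(x\in\mathbb Z).
\end{aligned}
$$
The four domains are disjoint, as are the four ranges, and each map is a finite disjoint union of integral rules. So this is an integral system.

Starting at $(q_*,x)^-$, it runs backwards through $B_x^-$, then forwards through $B_x^+$, and arrives at $(q_*,x+1)^-$. Thus $B^-\cup B^+$ is a line, and it is not recursive. ∎

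**Lemma 2.2.** *For every $\delta>0$ there are a system with a non-recursive line and numbers $a_v,b_v\in\mathbb Q_{>0}$, one pair for each state $v$, such that $|a_v/b_v-1|<\delta$ and every rule from $v$ to $w$ has $a=a_v$ and $b=b_w$.*

*Proof.* Start with the system of Lemma 2.1, with state set $V$. Let $N$ be a common multiple of all its numbers $a,b$. Choose $M$ coprime to $N$ so large that $\mu=N/M<\delta$. Then $\mathbb Z\cap\mu\mathbb Z=N\mathbb Z$. So distinct classes $i+N\mathbb Z$ of integers extend to disjoint progressions $i+\mu\mathbb Z$.

Consider a rule $(v,r+ak)\mapsto(w,s+bk)$. Choose integers $n_0,\dots,n_t\ge1/\mu$, with consecutive terms differing by at most 1, such that $n_0=\lceil a/\mu\rceil$ and $n_t=\lceil b/\mu\rceil$. Introduce new states $u_0,\dots,u_{t+1}$ for this rule, and replace it by the following rules.

* From $v$ to $u_0$: the identity on $i+\mu\mathbb Z$, for each class $i+N\mathbb Z\subset r+a\mathbb Z$.
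* From $u_0$ to $u_1$: the map $r+(a/n_0)k\mapsto s+(b/n_0)k$.
* From $u_l$ to $u_{l+1}$, for $1\le l\le t$: the identity on $s+(b/n_l)\mathbb Z$.
* From $u_{t+1}$ to $w$: the identity on $i+\mu\mathbb Z$, for each class $i+N\mathbb Z\subset s+b\mathbb Z$.

Do this for every rule. Domains remain disjoint, and so do ranges. The pair $(a_v,b_v)$ is $(\mu,\mu)$ at the old states. At $u_0$, $u_l$ and $u_{t+1}$ it is respectively
$$(a/n_0,\ \mu),\qquad (b/n_l,\ b/n_{l-1}),\qquad(\mu,\ b/n_t).$$
All the ratios lie in $[(1+\mu)^{-1},1+\mu]$.

The point $(v,r+ak)$ travels through $u_0,\dots,u_{t+1}$ to $(w,s+bk)$. So the old line is the intersection of a new line with $V\times\mathbb Q$, and that new line is not recursive. ∎

## 3. A criterion for undecidability

**Theorem 3.1.** *Let $A$ be a finitely generated group, $E\le A$ a subgroup, $\theta:E\to A$ an injective homomorphism, and $\psi:E\to\mathbb Z$ an epimorphism. Suppose that for every rational $t$ close enough to $1$ there is a homomorphism $\varphi_t:A\to\mathbb Q$ with finitely generated kernel such that*
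$$\varphi_t|_E=t\psi,\qquad \varphi_t\circ\theta=\psi .$$
*Put*
$$G=\langle A,c\mid c^{-1}ec=\theta(e),\ e\in E\rangle,\qquad D=G*_{\langle c\rangle}G',$$
*where $g\mapsto g'$ identifies $G$ with a second copy $G'$, and $c=c'$ in $D$.*

*Then $D$ has a finitely generated subgroup $L$ with undecidable membership problem. If $E\cong\mathbb Z$, then $L$ is a free product of a free group and finitely many groups of the form $\ker\varphi_t$.*

*Proof.* Take a system from Lemma 2.2 with $\delta$ small. Let $f$ be its partial injection and $O\subset V\times\mathbb Q$ its non-recursive line.

**Step 1: a partial action.** Put $\chi_v=b_v\varphi_{a_v/b_v}$, so that $\chi_v|_E=a_v\psi$ and $\chi_v\theta=b_v\psi$. Let $A$ act on the right on $V\times\mathbb Q$ by
$$(v,x)g=(v,x+\chi_v(g)).$$
The domain of each rule is one $E$-orbit, its range is one $\theta(E)$-orbit, and
$$f(ye)=f(y)\theta(e)\qquad(e\in E).\tag{1}$$
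Discard the rules that $O$ does not use, and put $Y_0=OA$. This set consists of finitely many $A$-orbits, since finitely many rule domains cover $O$.

**Step 2: completing the action.** Enlarge $Y_0$ as follows.

* For each $E$-orbit $yE$ outside the domain of $f$, let $E_y$ be the stabiliser of $y$ in $E$. Add a new $A$-orbit $\theta(E_y)\backslash A$ with base point $\bar y$, and set $f(ye)=\bar y\theta(e)$.
* For each $\theta(E)$-orbit $y\theta(E)$ outside the range of $f$, let $\theta(E^y)$ be the stabiliser of $y$ in $\theta(E)$. Add a new $A$-orbit $E^y\backslash A$ with base point $\bar y$, and set $f(\bar ye)=y\theta(e)$.

Repeat this indefinitely. On the union $Y$, the map $f$ is a bijection satisfying (1). Letting $c$ act by $f$ makes $Y$ a transitive $G$-set. Fix $x_0\in O$ and let $H$ be its stabiliser.

The action of $H$ on the Bass–Serre tree of $G$ expresses $H$ as the fundamental group of a graph of groups. Its vertex set is $Y/A$, its edge set is $Y/E$, and the edge $yE$ joins $yA$ to $ycA$. The vertex and edge groups are the point stabilisers in $A$ and in $E$.

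Each added vertex was attached by one edge whose group is the whole of the new vertex group. Such an attachment does not change the fundamental group. So $H$ is the fundamental group of the finite connected graph of groups given by $Y_0$ and the rules. Its vertex groups are the $\ker\chi_v$, and its edge groups are $\ker\psi$.

Hence $H$ is finitely generated. If $E\cong\mathbb Z$, the edge groups are trivial and $H$ is a free product of the stated form.

**Step 3: a double coset.** Since $x_0\langle c\rangle=O$ is infinite, $H\cap\langle c\rangle=1$. The set $O$ meets one of the finitely many $A$-orbits of $Y_0$ in a non-recursive set. Write this orbit as $\{v\}\times(x+d\mathbb Z)$. Choose $g\in G$ with $x_0g=(v,x)$ and $u\in A$ with $\chi_v(u)=d$. Then
$$gu^k\in H\langle c\rangle\iff(v,x+dk)\in O .$$
So membership in $H\langle c\rangle$ is undecidable.

**Step 4: doubling.** Let $L=\langle H,H'\rangle\le D$. An alternating product of nontrivial elements of $H$ and $H'$ is reduced in the amalgam, so $L=H*H'$. We claim that for $y\in G$,
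$$y\,(y')^{-1}\in L\iff y\in H\langle c\rangle .$$
If $y=hc^k$, then $y(y')^{-1}=h(h')^{-1}\in L$. Conversely, suppose $y\notin\langle c\rangle$ and $y(y')^{-1}\in L$. Comparing reduced forms gives $y(y')^{-1}=h_1h_2'$ with $h_1,h_2\in H$. Thus $h_1^{-1}y\in G\cap G'=\langle c\rangle$. This proves the claim, and the theorem follows from Step 3. ∎

### Proof of Theorem C

(1) Take $A=\langle a,b\rangle\cong\mathbb Z^2$, $E=\langle a\rangle$, $\theta(a)=b$ and $\psi(a)=1$. Put $\varphi_t(a)=t$ and $\varphi_t(b)=1$. The kernels are infinite cyclic, so $L$ is free. Here $G=\langle a,c\mid[a,c^{-1}ac]\rangle$, and the one-relator group is $G*_{c=w^2}\langle w\rangle$. By normal forms, its subgroup $\langle G,wGw^{-1}\rangle$ is $D$.

(2) Hyperbolic groups $F_s\rtimes\mathbb Z$ with $s\ge3$ exist [Br] and are virtually special [HW, Ag2]. Passing to finite index, choose one, $A$, with $b_1(A)\ge2$. Let $\varphi:A\to\mathbb Z$ be the projection.

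Choose $e_1,e_2\in\varphi^{-1}(1)$ that are independent in $H_1(A;\mathbb Q)$, and $\beta:A\to\mathbb Q$ with $\beta(e_1)=1$ and $\beta(e_2)=0$. Put $E=\langle e_1\rangle$, $\theta(e_1)=e_2$, $\psi=\varphi|_E$ and $\varphi_t=\varphi+(t-1)\beta$.

For $t$ near 1, $\ker\varphi_t$ is finitely generated [BNS], hence finitely presented [FH]. It is then free, being a finitely presented normal subgroup of infinite index in a group of cohomological dimension 2 [Bi]. So $L$ is free.

The subgroups $\langle e_1\rangle$ and $\langle e_2\rangle$ are maximal cyclic and not conjugate, and $\langle c\rangle$ is maximal cyclic in $G$. So $G$ and $D$ are hyperbolic by [BF]. Extend $\varphi$ to $G$ by $\varphi(c)=1$, and symmetrically to $D$. It maps each edge group isomorphically onto $\mathbb Z$, so its kernel in $D$ is $(F_s*\mathbb Z)*(F_s*\mathbb Z)$. Thus $D\cong F_{2s+2}\rtimes\mathbb Z$. ∎

## 4. Necklaces

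Let $\Gamma<\mathrm{Isom}(\mathbb H^n)$ be discrete and torsion-free. A *$\Gamma$-plane* is a 3-dimensional totally geodesic subspace $P$ whose stabiliser $\Gamma_P$ acts on it with finite covolume. This action is free, so $\Gamma_P$ is a hyperbolic 3-manifold group. Write $\partial P$ for the sphere at infinity and $\bar P=P\cup\partial P$.

**Definition.** A *necklace* consists of a loxodromic $c\in\Gamma$, an element $z$ of the commensurator of $\Gamma$ that commutes with $c$, and $\Gamma$-planes $(P_j)_{j\in\mathbb Z}$ with $cP_j=P_{j+m}$ for some $m\ge2$, such that:

* **(N1)** $Q_j=P_j\cap P_{j+1}$ has dimension 1 or 2, and $\hat E_j=\Gamma_{P_j}\cap\Gamma_{P_{j+1}}$ acts cocompactly on it;
* **(N2)** $\partial P_i\cap\partial P_j=\varnothing$ whenever $|i-j|\ge2$;
* **(N3)** $\partial P_i\cap z\,\partial P_j=\varnothing$ for all $i,j$.

By (N2) and periodicity, no $\partial P_j$ contains a fixed point of $c$. Put $\hat A_j=\Gamma_{P_j}$. A family indexed by $j$ is *periodic* if $c$ carries its $j$-th member to its $(j+m)$-th.

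**Theorem 4.1.** *If $\Gamma$ has a necklace, then $\Gamma$ contains a group $D$ as in Theorem 3.1. If all $Q_j$ are lines, the resulting $L$ is a free product of a free group and fibre groups of orientable finite covers of the manifolds $P_j/\hat A_j$.*

We use the following facts about the fundamental group $\Lambda$ of a finite-volume hyperbolic 3-manifold; see also [S2, §2]. Call a nonzero homomorphism $\Lambda\to\mathbb Q$ *fibred* if its kernel is finitely generated. By Stallings' theorem, the kernel is then the group of a fibre surface.

* **(T1)** $\Lambda$ is LERF [Ag2, Wi].
* **(T2)** A finitely generated subgroup whose limit set is not the whole sphere is geometrically finite, by tameness and the covering theorem. It is a retract of a finite-index subgroup [Ag2, Wi, CDW].
* **(T3)** The fibred classes are the rational points of a union of open convex cones in $H^1(\Lambda;\mathbb R)$ [Th].
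* **(T4)** Every rational class, restricted to a suitable finite-index subgroup, lies in the closure of such a cone [Ag1, Ag2, Wi].

### 4.1. Subgroups of one plane

Fix $j$. Write $P=P_j$ and $\hat A=\hat A_j$. Write $(Q^-,\hat E^-)=(Q_{j-1},\hat E_{j-1})$ and $(Q^+,\hat E^+)=(Q_j,\hat E_j)$. By (N2), $\partial Q^-\cap\partial Q^+=\varnothing$. Below, "sufficiently deep" means contained in a suitable fixed finite-index subgroup.

**Lemma 4.2.** *Let $Z^0\subset P$ be compact. Let $Z^\pm\subset P$ be nonempty closed $\hat E^\pm$-invariant sets lying in bounded neighbourhoods of $Q^\pm$. Let $A^*\le\hat A$ have finite index. For all sufficiently deep finite-index subgroups $E^\pm\le\hat E^\pm$:*

1. *$J=\langle E^-,E^+\rangle$ is the free product $E^-*E^+$, and is a retract of a finite-index subgroup of $\hat A$.*
2. *There is a finite-index subgroup $A\le A^*$ containing $J$ such that, with $E^0=1$,*
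$$aZ^\alpha\cap Z^\beta\ne\varnothing\ \Longrightarrow\ a\in E^\beta E^\alpha\qquad(a\in A;\ \alpha,\beta\in\{0,+,-\}).\tag{2}$$
*In particular $A\cap\hat E^\pm=E^\pm$.*

*Proof.* Choose disjoint closed neighbourhoods $\Theta^\pm$ of $\partial Q^\pm$ in $\bar P$, with $\Theta^\pm$ disjoint from $Z^0\cup Z^\mp$. The group $\hat E^\pm$ acts properly on $\bar P\setminus\partial Q^\pm$. So all but finitely many of its elements send $\bar P\setminus\Theta^\pm$ into $\Theta^\pm$. By residual finiteness, every nontrivial element of a sufficiently deep $E^\pm$ does so. We may also assume $E^\pm\le A^*$.

Ping-pong gives $J=E^-*E^+$, with limit set in $\Theta^-\cup\Theta^+$. This union does not cover the connected sphere $\partial P$. So (T2) gives part 1.

We next check (2) for $a\in J$. Write $a=ewe'$ with $e\in E^\beta$ and $e'\in E^\alpha$, where $w$ is either trivial or a reduced word whose first letter lies in $E^\tau$, $\tau\ne\beta$, and whose last letter lies in $E^\sigma$, $\sigma\ne\alpha$. If $w\ne1$, then $wZ^\alpha\subset\Theta^\tau$, which misses $Z^\beta$. This proves (2) on $J$.

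By cocompactness and discreteness, $\{a\in\hat A:aZ^\alpha\cap Z^\beta\neq\varnothing\}$ is a finite union of double cosets $E^\beta aE^\alpha$. By (T1), there is a finite-index $A$ with $J\le A\le A^*$ that omits a representative of each such double coset not contained in $J$. Then (2) holds on $A$. ∎

### 4.2. Compatible fibrations

This subsection extends Sun's matching argument [S2, §3] from one edge to a cycle.

For a group $\Lambda$, let $\mathcal V(\Lambda)$ be the direct limit of $\mathrm{Hom}(\Lambda_1,\mathbb Q)$ over its finite-index subgroups $\Lambda_1$. Two representatives of one element agree wherever both are defined, since $\mathbb Q$ is torsion-free. Being fibred does not depend on the representative. By part 1 of Lemma 4.2, the restriction map
$$\mathcal V(\hat A_j)\to\mathcal V(\hat E_{j-1})\oplus\mathcal V(\hat E_j)\quad\text{is onto.}\tag{3}$$

**Lemma 4.3.** *There is a periodic family of fibred classes $\xi_j\in\mathcal V(\hat A_j)$ with $\xi_j|_{\hat E_j}=\xi_{j+1}|_{\hat E_j}\ne0$.*

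*Proof.* Let $\mathcal W$ be the vector space of periodic families $(\xi_j)$ that agree on the groups $\hat E_j$. By (3) and $m\ge2$, it surjects onto each $\mathcal V(\hat A_j)$ and each $\mathcal V(\hat E_j)$. The latter is nonzero, since $\hat E_j$ is infinite cyclic or a closed hyperbolic surface group.

Consider the $2m$ conditions "$\xi_j$ is fibred" and "$\xi_j|_{\hat E_j}\ne0$", for $1\le j\le m$. If one of them holds at $\xi\in\mathcal W$, then for each $\eta\in\mathcal W$ it holds at $\xi+t\eta$ for all small rational $t$; this uses (T3). Given any $\xi$ and any one condition, (T4) and the surjections provide $\eta\in\mathcal W$ such that the condition holds at $\xi+t\eta$ for all small rational $t>0$. So the conditions can be imposed one after another. ∎

### 4.3. A combination lemma

Suppose $A_j\le\hat A_j$ is a periodic family of finite-index subgroups with
$$E_j:=A_j\cap\hat E_j=A_{j+1}\cap\hat E_j .$$
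Form the abstract amalgam
$$A=A_1*_{E_1}A_2*_{E_2}\cdots*_{E_{m-1}}A_m .$$
Put $E=E_m$ and $\theta(e)=c^{-1}ec\in E_0\le A_1$. Define $G$ and $D$ as in Theorem 3.1. There is a homomorphism $\pi:D\to\mathrm{Isom}(\mathbb H^n)$ that is the inclusion on each $A_j$ and on $\langle c\rangle$, with $\pi(g')=z\pi(g)z^{-1}$ for $g\in G$.

The next lemma is a local-to-global argument in the tradition of Gitik and Baker–Cooper [BC].

**Lemma 4.4.** *Given a periodic family of finite-index subgroups $A_j^*\le\hat A_j$, one can choose $A_j\le A_j^*$ as above so that $\pi$ embeds $D$ in $\Gamma$.*

*Proof.* Replace $A_j^*$ by $A_j^*\cap z^{-1}\Gamma z$. This ensures $\pi(D)\le\Gamma$.

**Constants.** Let $\ell$ be the axis of $c$. Call $\ell$, the $P_j$ and the $zP_j$ *pieces*. Each piece is convex and passes within a uniformly bounded distance of $\ell$. So their union is $r$-quasiconvex for some $r$. Put $\kappa=2r+1$.

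By the local-to-global principle for quasigeodesics [CDP, Ch. 3], there is an integer $R\geq1$ with the following property. If a sequence $y_0,\dots,y_k$ in $\mathbb H^n$ has $y_0=y_k$ and satisfies
$$|i-i'|-1\le d(y_i,y_{i'})\le\kappa|i-i'|\qquad\text{whenever }|i-i'|\le R,\tag{4}$$
then $k\le R$. Put $\rho=\kappa R$.

**Choice of subgroups.** Let $Z_j^\pm$ be the set of points of $P_j$ within distance $\rho$ of $P_{j\pm1}$. It lies in a bounded neighbourhood of $P_j\cap P_{j\pm1}$, since the two planes meet along this subspace at a positive minimal angle.

Let $Z_j^0$ be the union of $Z_j^-\cap Z_j^+$ with the set of points of $P_j$ that lie within distance $\rho$ of $\ell$, of some $P_i$ with $|i-j|\ge2$, or of some $z^{\pm1}P_i$. This set is compact. Indeed, subspaces with disjoint boundaries are close only along a compact set. Moreover, as $i\to\pm\infty$ the $\rho$-neighbourhoods of $P_i$ and $z^{\pm1}P_i$ converge to the fixed points of $c$, so only finitely many $i$ contribute.

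Choose a periodic family $E_j$ that is sufficiently deep for Lemma 4.2 in both $P_j$ and $P_{j+1}$. That lemma then gives a periodic family $A_j\le A_j^*$ satisfying (2).

**Claim.** *For each $y\in P_j$ there is $a\in A_j$ such that, for all $b\in A_j$ and all $\alpha$, $y\in bZ_j^\alpha$ implies $b\in aE^\alpha$.*

Drop the index from $Z_j^\alpha$. If $y\in aZ^0$ for some $a\in A_j$, this $a$ works by (2). Suppose there is no such $a$. Then $y$ cannot lie in both $aZ^+$ and $bZ^-$. Otherwise (2) would give $a^{-1}b=e^+e^-$ with $e^\pm\in E^\pm$, and so $(ae^+)^{-1}y\in Z^+\cap Z^-\subset Z^0$. So at most one sign $\alpha$ occurs, and any $a$ with $y\in aZ^\alpha$ works by (2). If no sign occurs, there is nothing to prove. This proves the claim.

**Cells and charts.** We have $G=K\rtimes\langle c\rangle$, where $K$ is the amalgam of all the $A_j$, $j\in\mathbb Z$, along the $E_j$. Hence $D=F\rtimes\langle c\rangle$ with $F=K*K'$.

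Attach to each piece $P$ a subgroup $A_P\le F$, by $A_{P_j}=A_j$, $A_{zP_j}=A_j'$ and $A_\ell=1$. A *cell* is a pair $\sigma=(gA_P,P)$ with $g\in F$. Its *support* is $|\sigma|=\pi(g)P$. The *chart* of $g\in F$ is the set of cells $(gA_P,P)$, as $P$ ranges over all pieces.

The cells that share a chart with $(gA_P,P)$ are those of the form $(gbA_{P'},P')$ with $b\in A_P$. The claim therefore gives:

> $(*)$ If $y\in|\sigma|$, then the cells that share a chart with $\sigma$ and whose supports come within distance $\rho$ of $y$ all lie in a single chart.

For $P=P_j$, apply the claim to $\pi(g)^{-1}y$ and take the chart of $ga$. For $P=zP_j$, conjugate by $z$ first; this is why the planes $z^{-1}P_i$ occur in the definition of $Z_j^0$. For $P=\ell$, the cell lies in only one chart.

**Injectivity.** Let $X$ be the graph whose vertices are the pairs $(\sigma,y)$ with $y\in|\sigma|$. Join $(\sigma,y)$ to $(\tau,x)$ when $\sigma$ and $\tau$ share a chart and $d(y,x)\le\kappa$.

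If $\sigma$ and $\tau$ share a chart, then
$$d_X\big((\sigma,y),(\tau,x)\big)\le d(y,x)+1.\tag{5}$$
To see this, divide $[y,x]$ into $\lfloor d(y,x)\rfloor+1$ equal parts, and move each interior division point a distance at most $r$ into the support of a cell of that chart. Since the groups $A_P$ generate $F$, it follows that $X$ is connected.

The cells of any path $(\sigma_0,y_0),\dots,(\sigma_k,y_k)$ with $k\le R$ lie in one chart. Indeed, suppose $\sigma_0,\dots,\sigma_i$ lie in one chart. Then each of $\sigma_0,\dots,\sigma_{i+1}$ shares a chart with $\sigma_i$ and comes within distance $\rho$ of $y_i$. So $(*)$ continues the induction. Together with (5), this shows that the points $y_i$ along any geodesic of $X$ satisfy (4).

Let $g\in F\cap\ker\pi$, let $\sigma=(A_\ell,\ell)$, and let $y\in\ell$. A geodesic from $(\sigma,y)$ to $(g\sigma,y)$ has length at most $R$, by the choice of $R$. So $\sigma$ and $g\sigma$ lie in one chart, which forces $g=1$.

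Thus $F\cap\ker\pi=1$. Since $D/F$ is abelian, $\ker\pi$ is central in $D$. The centre of the amalgam $D$ lies in $\langle c\rangle$, where $\pi$ is injective. So $\ker\pi=1$. ∎

### 4.4. Proof of Theorem 4.1

Take $(\xi_j)$ from Lemma 4.3. By (3), choose $\beta\in\mathcal V(\hat A_m)$ that vanishes on $\hat E_{m-1}$ and equals $\xi_m$ on $\hat E_m$. Choose a periodic family of finite-index subgroups $A_j^*$, preserving the orientation of $P_j$, on which these classes are defined. Apply Lemma 4.4. Rescale all the classes by one constant so that $\psi=\xi_m|_{E_m}$ has image $\mathbb Z$.

Define $\varphi_t:A\to\mathbb Q$ to be $\xi_j$ on $A_j$ for $1\le j<m$, and $\xi_m+(t-1)\beta$ on $A_m$. These agree on the amalgamated subgroups. We have $\varphi_t|_E=t\psi$, and $\varphi_t\theta=\psi$ by periodicity.

For $t$ near 1, $\varphi_t$ is fibred on every $A_j$, by (T3). It is nonzero on every edge group, so $\ker\varphi_t$ acts on the Bass–Serre tree of $A$ with finite quotient. The vertex stabilisers are fibre groups. Hence $\ker\varphi_t$ is finitely generated, and Theorem 3.1 applies.

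If all $Q_j$ are lines, then all $E_j$ are infinite cyclic and the edge stabilisers in $\ker\varphi_t$ are trivial. So $\ker\varphi_t$, and therefore $L$, is a free product of fibre groups and a free group. ∎

## 5. Necklaces in arithmetic lattices

We use the classification of arithmetic lattices in $\mathrm{Isom}(\mathbb H^n)$ for $n\ge4$; see [LM, BBKS].

* **Type I** lattices come from quadratic forms over totally real fields.
* **Type II** lattices have $n$ odd and come from skew-Hermitian forms over quaternion algebras.
* **Trialitarian** lattices have $n=7$.

Every non-cocompact arithmetic lattice is of type I over $\mathbb Q$. The commensurator of an arithmetic lattice is dense in $\mathrm{Isom}^+(\mathbb H^n)$. We pass freely to torsion-free, orientation-preserving subgroups of finite index.

In types I and II, diagonalising the form and taking subforms gives a $\Gamma$-plane. If $n>5$, it also gives a subgroup of $\Gamma$ that is an arithmetic lattice of type I or II in $\mathrm{Isom}(\mathbb H^5)$. This subgroup is cocompact exactly when $\Gamma$ is, since an indefinite rational form in six variables is isotropic. So it suffices to treat $n=4$, $n=5$ and the trialitarian case.

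We also use a standard fact: if $\Gamma_P$ and $\Gamma_{P'}$ act cocompactly on $P$ and $P'$, then $\Gamma_P\cap\Gamma_{P'}$ acts cocompactly on $P\cap P'$. So for cocompact $\Gamma$, the cocompactness in (N1) is automatic.

### 5.1. Dimensions 4 and 5

**Proposition 5.1.** *If $n\in\{4,5\}$, a finite-index subgroup of $\Gamma$ has a necklace. For $n=5$, all $Q_j$ are lines, and the manifolds $P_j/\hat A_j$ are noncompact if $\Gamma$ is not cocompact.*

*Proof.* **A stable configuration.** Choose a loxodromic $z\in\Gamma$ and put $c=z^2$. Identify $\Omega=\partial\mathbb H^n\setminus\mathrm{Fix}(z)$ with $\mathbb R^{n-1}\setminus\{0\}$. Then $z$ is a linear similarity and preserves the metric $|dx|/|x|$.

The closed manifold $\Omega/\langle z\rangle$ has dimension at least 3, so $c$ is represented by a smooth embedded loop in it. The preimage of this loop consists of two disjoint $c$-invariant curves $\gamma$ and $z\gamma$. Parametrise $\gamma$ by arclength, with $c\gamma(s)=\gamma(s+\lambda)$.

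For a large even $m$, put $h=\lambda/m$ and $x_j=\gamma(jh)$. Let $B_j$ be the closed Euclidean ball with centre $x_j$ and radius $\frac34h|x_j|$. The loop is smooth and embedded, and $|x_{j+1}-x_j|=(1+o(1))h|x_j|$ uniformly in $j$. So for large $m$:

* the spheres $\partial B_j$ and $\partial B_{j+1}$ cross transversally;
* $B_i\cap B_j=\varnothing$ for $|i-j|\ge2$;
* $B_i\cap zB_j=\varnothing$ for all $i,j$.

If $n=4$, put $S_j=\partial B_j$. Consecutive spheres meet in a circle.

If $n=5$, choose a periodic family of affine hyperplanes $\Sigma_j\subset\mathbb R^4$ through $x_{j-1},x_j,x_{j+1}$, with $\Sigma_j\ne\Sigma_{j+1}$. Put $S_j=\partial B_j\cap\Sigma_j$. The 2-plane $\Sigma_j\cap\Sigma_{j+1}$ contains both centres, so $S_j\cap S_{j+1}$ consists of two points.

The 2-sphere $S_j$ corresponds to a 4-dimensional subspace $U_j\subset\mathbb R^{n,1}$. The intersection $U_j\cap U_{j+1}$ is Lorentzian and has the least possible dimension, $7-n$. This property persists under small periodic perturbations. So do (N2) and (N3), since $\langle z\rangle$ acts properly on $\Omega$. It remains to perturb $U_1,\dots,U_m$ to $\Gamma$-planes with cocompact intersections.

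**The cocompact case.** Translates of a $\Gamma$-plane by the commensurator are $\Gamma$-planes, and they are dense among all 3-planes. Any sufficiently close approximation works.

**The non-cocompact case.** We may assume $\Gamma\le SO(q,\mathbb Z)$, where $q$ is the orthogonal sum of a rational hyperbolic plane and a positive definite form. Choose a rational subspace $W$ of dimension $7-n$ in the definite summand. A definite rational form in two or three variables is anisotropic over some $\mathbb Q_p$, by Hilbert reciprocity. Fix such a prime $p$ for $W$.

Write $W^\perp$ as a direct sum $W_1\oplus W_2$ of rational subspaces, not necessarily orthogonal. For $n=4$, take two negative lines. For $n=5$, take two hyperbolic planes, by splitting a basis of isotropic vectors into pairs.

Then $U=W\oplus W_1$ and $U'=W\oplus W_2$ have signature $(3,1)$ and meet transversally in $W$. For $n=5$, both are isotropic over $\mathbb Q$.

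Transversality and anisotropy are open conditions over $\mathbb Q_p$. So there is a compact open subgroup $\mathcal K\le SO(q,\mathbb Q_p)$ such that $gU\cap g_1U'$ is anisotropic over $\mathbb Q_p$ for all $g,g_1\in\mathcal K$. Replace $\Gamma$ by $\Gamma\cap\mathcal K$ before choosing $z$.

By weak approximation [PR, Ch. 7], $\Delta=SO(q,\mathbb Q)\cap\mathcal K$ is dense in $SO(q,\mathbb R)$. Approximate $U_j$ by a member of $\Delta U$ for odd $j$, and by a member of $\Delta U'$ for even $j$. This can be done periodically, since $c\in\Delta$ and $m$ is even.

The new $U_j$ are rational, so they define $\Gamma$-planes. For $n=5$ they are isotropic, so the quotients are noncompact. Each $U_j\cap U_{j+1}$ is rational and anisotropic, so its integral orthogonal group acts cocompactly on $Q_j$. A finite-index subgroup of that group, extended by the identity on the orthogonal complement, lies in $\hat E_j$. This gives (N1). ∎

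### 5.2. Trialitarian lattices

In $\mathbb H^7$, intersections of 3-planes are not stable, so a different construction is needed.

We use the following results of [BSS, §§2–3]. The lattice $\Gamma$ is cocompact. Its commensurator in $\mathrm{Isom}^+(\mathbb H^7)=\mathbf G(\mathbb R)$ is $\mathbf G(k)$, where $k\subset\mathbb R$ is a number field and $\mathbf G$ is a $k$-form of $\mathbf{PSO}_{7,1}$. There is an orthogonal decomposition into 2-dimensional subspaces
$$\mathbb R^{7,1}=W_0\oplus W_1\oplus W_2\oplus W_3,$$
with $W_0$ Lorentzian, such that $U_i=W_0\oplus W_i$ defines a $\Gamma$-plane $\Pi_i$ for $i=1,2,3$. These planes meet pairwise orthogonally in the line $\ell_0$ defined by $W_0$.

**Proposition 5.2.** *A torsion-free trialitarian lattice has a necklace in which all $Q_j$ are lines.*

*Proof.* **Step 1: Zariski density.** Let $\mathbf A_i$ be the identity component of the Zariski closure of $\Gamma_{\Pi_i}$. Its real Lie algebra lies in $\mathfrak{so}(U_i)\oplus\mathfrak{so}(4)$ and projects onto the first factor, by Borel density. By Levi's theorem it contains a copy of $\mathfrak{so}(3,1)$, which must project trivially to $\mathfrak{so}(4)$. So it contains $\mathfrak{so}(U_i)$.

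The three algebras $\mathfrak{so}(U_i)$ generate $\mathfrak{so}(7,1)$. Hence the $\mathbf A_i$ generate $\mathbf G(\mathbb C)$. Read the indices of $\Pi_i$, $U_i$ and $\mathbf A_i$ modulo 3. By [Bo, Prop. 2.2], there is $m_0$ such that every product $\mathbf A_{i+1}\cdots\mathbf A_j$ with $j-i\ge m_0$ equals $\mathbf G(\mathbb C)$.

The set
$$\Lambda_i=\{a\in\Gamma_{\Pi_i}\cap\mathbf A_i:\ d(\ell_0,a\ell_0)\ge2\}$$
is Zariski dense in $\mathbf A_i$. Indeed, the stabiliser of $\ell_0$ in $\Gamma_{\Pi_i}\cap\mathbf A_i$ acts cocompactly on $\ell_0$, so the omitted elements form finitely many double cosets of it. Let $p$ be the orthogonal projection to $W_0$. The regular function $a\mapsto\mathrm{tr}(papa^{-1})$ is constant on each such double coset, but is not constant on the irreducible variety $\mathbf A_i$.

**Step 2: the chain.** Fix a multiple $m$ of 3 with $m\ge2m_0$. Choose $a_j\in\Lambda_j$ for $j\in\mathbb Z$, with $a_{j+m}=a_j$. Put
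$$g_0=1,\qquad g_j=g_{j-1}a_j,\qquad c=g_m,\qquad P_j=g_j\Pi_j=g_{j-1}\Pi_j .$$
Then $cP_j=P_{j+m}$. The planes $P_j$ and $P_{j+1}$ meet orthogonally in the line $Q_j=g_j\ell_0$. So (N1) holds.

Let $\sigma_j\subset P_j$ be the common perpendicular of $Q_{j-1}$ and $Q_j$. It has length at least 2. Let $M_j\subset\bar{\mathbb H}^7$ be the closed half-space that is bounded by the perpendicular bisector of $\sigma_j$ and contains $Q_j$. The planes $P_{j\pm1}$ are orthogonal to $\sigma_j$ at its endpoints. Hence $\bar P_{j+1}\subset M_j$ and $\bar P_{j-1}\cap M_j=\varnothing$.

We show that $M_{j+1}\subset\operatorname{int}M_j$. Let $x,y\in Q_j$ be the endpoints of $\sigma_j,\sigma_{j+1}$ on $Q_j$. Let $u,v$ be the unit tangent vectors of these segments there, pointing away from $Q_j$, and let $s,s_1\ge1$ be their half-lengths. In the hyperboloid model, $u$ and $v$ are orthogonal to each other and to both $x$ and $y$. The unit normals to the two bisectors, pointing away from $Q_j$, are
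$$\nu=x\sinh s+u\cosh s,\qquad\nu_1=y\sinh s_1+v\cosh s_1 .$$
Thus $\langle\nu,\nu_1\rangle\le-\sinh^21<-1$. So $\nu+\nu_1$ is timelike, and it pairs negatively with $x$. The closed half-spaces $\langle\cdot,\nu\rangle\ge0$ and $\langle\cdot,\nu_1\rangle\ge0$ are therefore disjoint, including at infinity. This is the required inclusion.

For $j\ge i+2$ we get $\bar P_j\subset M_{j-1}\subset M_{i+1}$, which misses $\bar P_i$. This is (N2). Also $cM_0=M_m\subset\operatorname{int}M_0$, so $c$ is loxodromic.

**Step 3: a generic choice.** Let $V_j=g_jU_j$ be the subspace defining $P_j$. If $m/2\le j-i\le m$, the condition $V_i\cap V_j=0$ reads
$$U_i\cap a_{i+1}\cdots a_jU_j=0 .$$
After complexifying, this is a Zariski-open condition on $(a_1,\dots,a_m)\in\mathbf A_1\times\dots\times\mathbf A_m$. It is nonempty. Indeed, $a_{i+1},\dots,a_j$ are distinct coordinates, so their product ranges over $\mathbf G(\mathbb C)$, and some element of $\mathbf G(\mathbb C)$ sends $U_j\otimes\mathbb C$ to $U_i^\perp\otimes\mathbb C$.

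Up to periodicity there are finitely many such conditions. By Step 1 we can choose the $a_j\in\Lambda_j$ to satisfy all of them. Every residue class modulo $m$ has a representative with absolute value in $[m/2,m]$. Consequently,
$$\text{for all }i,j\text{ there is }l\in\mathbb Z\text{ with }V_i\cap c^lV_j=0.\tag{6}$$

**Step 4: the element $z$.** Let $\mathbf T$ be a maximal $k$-torus of $\mathbf G$ containing the semisimple element $c$. By (6), each set
$$\mathbf T_{ij}=\{z\in\mathbf T:V_i\cap zV_j=0\}$$
is a nonempty Zariski-open subset of $\mathbf T$.

Let $\mathcal N$ be a compact neighbourhood of 1 in $\mathbf T(\mathbb R)$. The compact set $\mathcal N\,\partial P_j$ avoids the fixed points of $c$. So only finitely many pairs $(i,j)$ with $1\le j\le m$ satisfy $\partial P_i\cap\mathcal N\,\partial P_j\ne\varnothing$.

The intersection of the corresponding sets $\mathbf T_{ij}$ meets the interior of $\mathcal N$ in a nonempty open set. By real approximation [PR, Ch. 7], $\mathbf T(k)$ is dense in $\mathbf T(\mathbb R)$. So this open set contains some $z\in\mathbf T(k)$. This $z$ commensurates $\Gamma$, commutes with $c$, and satisfies (N3). ∎

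### 5.3. Proof of Theorem A

By the reductions at the start of this section and Propositions 5.1 and 5.2, some subgroup of $\Gamma$ has a necklace. By Theorems 4.1 and 3.1, there are finitely generated subgroups $L\le D\le\Gamma$ such that membership in $L$ is undecidable in $D$. Words in the generators of $D$ can be rewritten in those of $\Gamma$, so it is undecidable in $\Gamma$.

For $n\ge5$, all the $Q_j$ are lines, so $L$ is a free product of fibre groups and a free group. If $\Gamma$ is cocompact, the fibres are closed surfaces. Otherwise the manifolds $P_j/\hat A_j$ are noncompact, the fibre groups are free, and $L$ is free. ∎
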